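\documentclass[10pt,british]{amsart}
\usepackage{babel,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{co}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\fr}{\mathfrak}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Transversely paracomplex Anosov actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anosov actions of $\R^k$, $k\ge2$, which preserve a linear connection
and have dense compact orbits are studied under the assumption that the
stable and unstable bundles of one element are smooth. It is proved that
such an action is algebraic up to a finite cover, unless its orbit
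foliation fibres over the geodesic foliation of a negatively curved
locally symmetric manifold. In all cases the universal cover is shown to
be homogeneous. The Katok-Spatzier alternative is thereby obtained for
transversely paraHermitian, in particular for contact, Anosov actions
with smooth splitting.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns the paracomplex geometry carried by a hyperbolic
action. Suppose that an element of an action of $\R^k$ is Anosov and that
its unstable and stable bundles $E^+,E^-$ are smooth, that is,
$C^\infty$. The endomorphism $P$ equal to $\pm1$ on $E^\pm$ is then an
integrable paracomplex structure transverse to the orbits, and every
invariant pseudo-Riemannian metric is transversely paraHermitian. Ivanov
and Zamkovoy \cite{IZ} study such structures by means of connections for
which both eigen-distributions are parallel. A similar connection appears below in the
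classification of Anosov actions of higher rank.

In rank one the subject is classical. Ghys \cite{Gh} classified the
3-dimensional flows with smooth splitting. Using the connection of Kanai
\cite{Kan}, Benoist, Foulon and Labourie \cite{BFL} showed that a contact
Anosov flow with smooth splitting is a locally symmetric geodesic flow,
up to finite covers and a time change. Benoist and Labourie \cite{BL}
treated diffeomorphisms preserving a connection, and Fang \cite{Fa}
treated 5-dimensional flows preserving a pseudo-Riemannian metric.

For $k\ge2$, the Katok-Spatzier conjecture (see \cite{SV}) predicts that
an Anosov action is algebraic, up to finite covers, unless it has a
factor of rank one. Vinhage \cite{Vi} found that a time change of a
product of Anosov flows can destroy all such factors. One must therefore
either assume that the Anosov elements are dense or admit factors of the
orbit foliation. The conjecture is known for $\mathbb Z^k$-actions on
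nilmanifolds \cite{RHW}. For $\R^k$-actions, the classification theorems
of \cite{SV,DSVX} assume that the Anosov elements are dense, and require
the coarse Lyapunov bundles to be one-dimensional or to satisfy a
conformality condition. The higher rank analogue of \cite{BFL} was taken
up by Almeida \cite{Al}, who obtained a partial extension to contact
actions. As far as we know, it has remained open even in the contact
case.

We solve this problem for all actions which preserve a connection. A
single Anosov element suffices, and nothing is assumed about the Lyapunov
spectrum.

\begin{thm}\label{main}
Let $\alpha$ be a smooth Anosov action of $\R^k$, $k\ge2$, on a closed
connected manifold $M$, whose compact orbits are dense. Suppose that the
bundles $E^\pm$ of one Anosov element are smooth and that $\alpha$
preserves a smooth linear connection. After passing to a finite cover, at
least one of the following holds:
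\begin{enumerate}
\item[a)] $\alpha$ is smoothly conjugate to an algebraic action;
\item[b)] there is a smooth submersion of $M$ onto the unit tangent
bundle of a closed locally symmetric manifold of negative curvature which
maps every orbit of $\alpha$ onto an orbit of the geodesic flow.
\end{enumerate}
\end{thm}

\begin{co}\label{para}
The same alternative holds for every smooth Anosov action of $\R^k$ with
smooth $E^\pm$ which preserves a smooth pseudo-Riemannian metric, or a
smooth 2-form that is non-degenerate on $E^+\oplus E^-$. In particular,
it holds for contact Anosov actions with smooth splitting.
\end{co}

Both cases of the alternative are governed by a lattice.

\begin{thm}\label{struct}
Under the hypotheses of Theorem~\ref{main}, the diffeomorphisms of the
universal cover $\wt M$ which preserve $E^\pm$ and commute with $\alpha$
act transitively. After passing to a finite cover, there is a
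homomorphism with solvable kernel from $\pi_1(M)$ onto a cocompact
lattice $\Lambda$ in a possibly trivial connected semisimple group $S$
without centre and compact factors. Moreover, the orbit space of $\wt M$
fibres equivariantly over the orbit space of the Weyl chamber flow of
$S$.
\end{thm}

We shall see that a) holds whenever $\Lambda$ has no irreducible factor
of real rank one. This gives

\begin{co}
Under the hypotheses of Theorem~\ref{main}, if $\pi_1(M)$ is amenable, or
is an irreducible lattice of real rank at least two, then $\alpha$ is
algebraic up to a finite cover.
\end{co}

Case b) contains non-algebraic actions (Example~\ref{ex}), so it cannot
be omitted. We do not prove the Katok-Spatzier conjecture in general:
both the smoothness of $E^\pm$ and the connection are used.

The construction of a homogeneous model follows Singer \cite{Si}, Gromov
\cite{Gr} and \cite{BFL}. The use of loxodromic elements in the Zariski
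closure of the fundamental group comes from \cite{BL}. In higher rank two
further difficulties appear. First, a deck transformation may translate
an orbit by an amount which its eigenvalues do not detect, in the manner
of a Margulis invariant. We control this by the familiar exponential
distortion of unipotent elements (Lemma~\ref{dist}). Second, a periodic
element need not be Anosov. We deal with this by a convexity argument
comparing the compact orbits permuted by the Weyl group
(Proposition~\ref{minimal}).

\section{Preliminaries}

Let $\alpha$ be a smooth locally free action of $\R^k$ on $M$, generated
by vector fields $X_1,\dots,X_k$. It is \emph{Anosov} if for some
$a\in\R^k$ there is an invariant splitting
$$TM=\langle X_1,\dots,X_k\rangle\oplus E^+\oplus E^-$$
such that $\alpha(sa)$, $s>0$, expands $E^+$ and contracts $E^-$
exponentially. The bundles $E^\pm$ are tangent to the \emph{strong}
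leaves $W^\pm(z)$, whose saturations by orbits are the \emph{weak}
leaves. We write $\Gamma$ for the deck group of $\wt M$, and use the same
letters for objects on $M$ and their lifts.

The elements which expand $E^+$ and contract $E^-$ exponentially form an
open convex cone $\mathcal C\subset\R^k$. Let $V_0$ be the subspace of
those $v$ for which $\sup_M\|d\alpha(sv)\|$ grows at most polynomially in
$|s|$, and put $V=\R^k/V_0$. Since $\mathcal C+V_0=\mathcal C$, we may
also regard $\mathcal C$ as a cone in $V$.

The action is \emph{algebraic} if $M=\Gamma\backslash G_1/K$, where $G_1$
is a connected Lie group, $K$ is compact, $\Gamma$ is a cocompact lattice
and $\R^k$ acts by right translations through $N(K)/K$. This is the case
as soon as a connected Lie group of diffeomorphisms of $\wt M$ contains
$\Gamma$, commutes with $\alpha$, and acts properly and transitively.

If $\alpha$ preserves a volume form, then its compact orbits are dense by
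the closing lemma \cite[Theorem 2.4]{KS}. From now on we assume the
hypotheses of Theorem~\ref{main}. They pass to finite covers.

\begin{lem}\label{dense}
Every weak leaf is dense in $M$, and $\alpha$ has a dense orbit.
\end{lem}
\begin{proof}
Let $F$ be the closure of a weak stable leaf. If a point $p$ of a compact
orbit is close to $z\in F$, then $W^-(z)$ meets the weak unstable leaf of
$p$. Applying $\alpha(-sa)$, we find that $F$ meets, and hence contains,
the orbit of $p$. Thus $F$ is open and $F=M$. The unstable case is
symmetric. A non-empty invariant open set contains the weak leaves of a
compact orbit, so it is dense, and Baire's theorem applies.
\end{proof}

An element of a real reductive group is \emph{loxodromic} if its
hyperbolic Jordan component is conjugate into an open Weyl chamber. We
quote four theorems.
\begin{enumerate}
\item[(P)] A finite-dimensional Lie algebra of vector fields generated by
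complete fields integrates to an action of the simply connected Lie group
\cite[Chapter IV]{Pa}.
\item[(L)] The loxodromic elements of a Zariski dense subsemigroup of a
Zariski connected real reductive group are Zariski dense
\cite{BL,Pr}; see also \cite[Chapter 6]{BQ}.
\item[(A)] For a discrete subgroup of a connected Lie group, the closure
of its image modulo the radical has solvable identity component
\cite[Theorem 8.24]{Ra}.
\item[(M)] Let $\Lambda$ be a lattice in a connected semisimple group $S$
without centre and compact factors, all of whose irreducible factors have
real rank at least two. Then $\Lambda$ has finite abelianization. For
every real linear representation of $\Lambda$, the Zariski closure of the
image has Lie algebra isomorphic to the sum of a quotient of $\fr s$ and
a compact semisimple algebra.
\end{enumerate}
Statement (M) is Margulis' superrigidity theorem \cite[Chapter IX]{Ma},
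\cite[Chapter 16]{Mo}, applied to each irreducible factor.

We also use some standard facts \cite{Ra}. A finitely generated linear
group has a neat subgroup of finite index. Neat groups are torsion-free,
have Zariski connected closure, and have neat images under algebraic
homomorphisms. A discrete subgroup of a simply connected nilpotent group
is cocompact in a unique connected subgroup, its Malcev closure. Finally,
a discrete Zariski dense subgroup of a connected semisimple group has
discrete normalizer, because the identity component of the normalizer
centralizes it.

\section{The canonical connection and homogeneity}

Let $\nabla'$ be the invariant connection. Define $\nabla$ by
$$\nabla X_i=0,\qquad \nabla_YZ=(\nabla'_YZ)^\pm
\quad\text{for sections $Z$ of $E^\pm$},$$
where $(\cdot)^\pm$ is the projection to $E^\pm$. This connection is
smooth and invariant, and $\nabla P=0$. When $\nabla'$ is a Levi-Civita
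connection, it is the transverse version of the canonical connection
$\nabla^0$ of \cite{IZ}.

Let $T^\pm$ be the model fibres of $E^\pm$ and put $T=T^+\oplus T^-$. Let
$\mathcal G$ be the Lie group of diffeomorphisms of $\wt M$ which
preserve the $X_i$, $E^\pm$ and $\nabla$.

\begin{pro}\label{hom}
The identity component $\mathcal G^0$ is transitive on $\wt M$. The
isotropy group of $\mathcal G$ is open in a real algebraic subgroup of
$GL(T^+)\times GL(T^-)$.
\end{pro}
\begin{proof}
Let $\mathcal F\to M$ be the bundle of adapted frames, with structure
group $GL(T^+)\times GL(T^-)$. The soldering form and the connection form
identify its tangent vectors with pairs $(\zeta,A)$, where
$\zeta\in\R^k\oplus T$ and $A\in\fr{gl}(T^+)\oplus\fr{gl}(T^-)$.

The constant field $(\zeta,A)$ is complete if $\zeta$ lies in $\R^k$,
$T^+$ or $T^-$. In the first case its integral curves lie over orbits of
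one-parameter subgroups, and the claim is clear. Let $\zeta\in T^+$. The
integral curve through $u$ exists for $|s|\le1$ provided there is a curve
in $M$ whose velocity is the parallel translate of $ue^{sA}\zeta$. By
compactness of $M$, such a curve exists if these vectors are shorter than
a fixed $\varepsilon>0$. The affine map $\alpha(-ra)$, with $r$ large,
reduces the general case to this one. The case of $T^-$ is symmetric. In
particular, the geodesics tangent to $E^\pm$ are complete.

Let $\kappa_m$ be the equivariant function on $\mathcal F$ formed by the
components of the torsion, the curvature and their first $m$ covariant
derivatives. Let $w_m$ be its value at a frame over a point with dense
orbit. The stabilizers $H_m$ of the $w_m$ are algebraic and decrease, so
we can choose $m$ with $H_m=H_{m+1}$. The orbit of $w_{m+1}$ is open in
its closure, and this closure contains the image of $\kappa_{m+1}$.
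Therefore the closed set
$$Q=\kappa_{m+1}^{-1}(w_{m+1})$$
is a principal $H_m$-bundle over an invariant open set $\Omega\subset M$.
The set $\Omega$ contains a dense orbit, so it is connected.

On $Q$ the equation $d\kappa_m(\zeta,A)=0$ is linear with constant
coefficients, and it determines $A$ from $\zeta$ modulo the Lie algebra
of $H_m$. Its space of solutions $\fr e$ thus has dimension at most
$\dim Q$. Hence the constant fields in $\fr e$ trivialize $TQ$. They form
a Lie algebra on $Q$, since torsion and curvature are constant there.
Those with $\zeta$ in $\R^k$, $T^+$ or $T^-$ span $\fr e$, and they are
complete on $Q$ because $Q$ is closed. By (P), a component of $Q$ is a
quotient of the simply connected group of $\fr e$ by a discrete subgroup.
Left translations preserve the soldering and connection forms. They
therefore act transitively on the universal cover of $\Omega$, preserving
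the whole structure, and their isotropy group induces $H_m^0$.

It remains to show that $\Omega=M$. The set $\Omega$ contains a compact
orbit, and hence the strong leaves through its points. The geodesics
issuing from such a point and tangent to $E^\pm$ are complete inside
$\Omega$. By homogeneity of the universal cover, the same holds at every
point of $\Omega$. A boundary point of $\Omega$ in a strong leaf would be
reached by such a geodesic. So $\Omega$ is a union of strong leaves and
of orbits, and $\Omega=M$.
\end{proof}

We now replace $\mathcal G$ by the Zariski closure of $\Gamma$.

\begin{pro}\label{zar}
After passing to a finite cover, there is a closed connected subgroup
$G\subset\mathcal G$, containing $\Gamma$ and $\alpha(\R^k)$, such that:
\begin{enumerate}
\item[i)] $\wt M=G/H$ with $H$ connected, and $\R^k$ is the centre of
$\fr g$;
\item[ii)] $\Ad G$ and $\Ad H$ are identity components of real algebraic
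groups;
\item[iii)] $\Ad\Gamma$ is neat and Zariski dense in $\Ad G$;
\item[iv)] $\fr h$ contains an element $L$ which is diagonalizable over
$\R$, positive on $T^+$ and negative on $T^-$.
\end{enumerate}
\end{pro}
\begin{proof}
By Proposition~\ref{hom}, $\mathcal G$ has finitely many components, so
we may assume $\Gamma\subset\mathcal G^0$. Let $o\in\wt M$ lie over a
compact orbit. The lattice of periods of this orbit meets $\mathcal C$.
Hence
\begin{equation}\label{g1}
\alpha(v)\gamma_1o=o\qquad\text{for some }v\in\mathcal C,\
\gamma_1\in\Gamma.
\end{equation}
The hyperbolic Jordan component of the derivative of $\alpha(v)\gamma_1$
at $o$ is $\exp L$, where $L$ lies in the isotropy algebra and has the
properties in iv). The Lie algebra $\fr e$ of $\mathcal G$ is spanned by
the isotropy algebra, by $\R^k$ and by $\ad$-nilpotent eigenvectors of
$L$. Thus $\ad\fr e$ is generated by algebraic subalgebras, and so it is
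algebraic.

The Lie algebra of the stabilizer of the orbit of $o$ contains $L$ and
its centralizer, so it is its own normalizer. Consequently the orbit
space of $\wt M$ is a manifold which covers an orbit of $\mathcal G^0$ in
a Grassmannian of $\fr e$. The group $\Gamma$ has a dense orbit there,
and orbits of algebraic groups are locally closed. Hence the preimage
$\mathcal G_1\subset\mathcal G^0$ of the Zariski closure of $\Ad\Gamma$
has an open orbit in $\wt M$.

This orbit is invariant under $\Gamma$ and $\alpha$. It contains a point
over a compact orbit together with its two strong leaves. By homogeneity
it contains the strong leaves of all its points, so it is $\wt M$. The
isotropy group of $\mathcal G_1$ is open in an algebraic group, whence
$G=\mathcal G_1^0$ has finite index in $\mathcal G_1$. Pass to a subgroup
of finite index of $\Gamma\cap G$ with neat adjoint image. We have
$L\in\fr h$ because a Zariski closure contains Jordan components. Central
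elements of $\fr g$ commute with $L$, so they lie in $\fr h\oplus\R^k$.
They lie in $\R^k$ because $\fr h$ acts faithfully on $T$.
\end{proof}

\section{Periodic elements}

Let $H'=H\times\alpha(\R^k)$ be the stabilizer of the orbit of $o$. Then
$T=\fr g/\fr h'$. The stabilizers $P^\pm$ of the two weak leaves of $o$
have Lie algebras
$$\fr p^+=\fr h'+\fr g_{>0},\qquad \fr p^-=\fr h'+\fr g_{<0},$$
where $\fr g$ is graded by $L$, and $\fr g_0\subset\fr h'$. These
algebras are self-normalizing, so $P^\pm$ are closed. Let $R$ be the
quotient of the Zariski closure of $\Ad G$ by its unipotent radical.
Write $r:G\to R$ for the projection and $\fr u$ for its kernel in
$\fr g$. This is a nilpotent ideal containing $\R^k$, and
$\fr r=\fr g/\fr u$ is reductive.

Define a homomorphism $t:H'\to V$ by
$$t(h)=v \bmod V_0\qquad\text{if}\qquad \alpha(v)h\in H.$$
It is well defined because the kernel of the action lies in $V_0$. We
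denote its differential by $t$ as well.

We say that $\gamma\in\Gamma$ \emph{fixes an orbit} if it is conjugate in
$G$ to some $h\in H'$. In that case $\Ad h$ acts on $T$ as the derivative
of $\alpha(v)$ at a fixed point in $M$, where $v$ represents $t(h)$. The
subspace $V_0$ contributes only polynomial growth, and $\fr g$ embeds
$H$-equivariantly in $\R^k\oplus T\oplus\fr{gl}(T)$. Hence, with a
uniform constant $C$,
\begin{equation}\label{spec}
\text{the spectral radii of }\Ad\gamma^{\pm1}\text{ are at most }
e^{C|t(h)|}.
\end{equation}

An element $g\in G$ is \emph{regular} if the multiplicity of the
eigenvalue $1$ of $\Ad g$ equals the rank of $\fr g$. This is the
condition $p(r(g))\ne0$ for a certain non-zero polynomial $p$ on $R$.

\begin{lem}\label{reg}
A regular element of $H'$ does not have the eigenvalue $1$ on $T$. If
$\Gamma_o=\Gamma\cap H'$ contains a regular element, then $\Gamma_o$ is
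abelian and $t(\Gamma_o)$ spans $V$.
\end{lem}
\begin{proof}
The algebra $\fr h'$ contains $\fr g_0$, and hence a Cartan subalgebra of
$\fr g$. So the eigenvalue $1$ already has multiplicity at least
$\operatorname{rank}\fr g$ on $\fr h'$. This proves the first claim.

Let $\gamma\in\Gamma_o$ be regular, with $\alpha(v)\gamma o=o$. Consider
the fixed points of $\alpha(v)$ in $M$ at which the derivative has the
same characteristic polynomial as at the image of $o$. They form a
compact invariant set. By the first claim and the implicit function
theorem, each orbit in this set is open in it. Hence the orbit of $o$ is
compact in $M$. The group $\Gamma_o$ acts on its lift freely and
cocompactly by translations, and the lemma follows.
\end{proof}

\begin{lem}\label{generic}
There is a regular $\gamma_0\in\Gamma$, with $r(\gamma_0)$ loxodromic,
which is conjugate to an element $h\in H'$ with $t(h)\in\mathcal C$.
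\end{lem}
\begin{proof}
Take $\gamma_1\in\Gamma$ as in \eqref{g1}. The map $\alpha(v)\gamma_1$
expands $W^+(o)$, so $o$ is its only fixed point there. Hence $W^+(o)$
meets the orbit of $o$ only at $o$. We can therefore extend $t$ to a
homomorphism $P^+\to V$ by requiring $\alpha(t(g))g$ to preserve
$W^+(o)$.

Let $Y=G/P^+$ be the space of weak unstable leaves. By Lemma~\ref{dense},
$\Gamma$ acts minimally on $Y$. The base point $y_0$ is an attracting
fixed point of $\gamma_1$. Choose a small ball $B\ni y_0$ in its basin
with $\gamma_1\overline B\subset B$, and a section
$\sigma:\overline B\to G$. The set
$$\Sigma=\{\gamma\in\Gamma:\ \gamma\overline B\subset B,\quad
t(\sigma(\gamma y)^{-1}\gamma\sigma(y))\in\mathcal C
\text{ for all }y\in\overline B\}$$
is a semigroup. Each $\gamma\in\Sigma$ fixes a point of $B$, by Brouwer's
theorem. So $\alpha(v)\gamma$ preserves a strong unstable leaf for some
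$v\in\mathcal C$. It expands this leaf and thus has a fixed point. Hence
$\gamma$ fixes an orbit, with $t\in\mathcal C$.

The Zariski closure of $\Ad\Sigma$ is a group. Let $\Gamma^*$ be its
preimage in $\Gamma$. If $\delta y_0\in B$, then
$\delta\gamma_1^n\in\Sigma$ for all large $n$. It follows that
$\gamma_1\in\Gamma^*$ and $\delta\in\Gamma^*$. Now suppose that
$\delta B\cap B\ne\emptyset$. By minimality there is $\eta\in\Gamma$ with
$\eta y_0\in\delta B\cap B$. Then $\eta$ and $\delta^{-1}\eta$ lie in
$\Gamma^*$, and so does $\delta$. Such elements $\delta$ generate
$\Gamma$, since the translates of $B$ cover the connected space $Y$.
Therefore $\Ad\Sigma$ is Zariski dense, and (L) completes the proof.
\end{proof}

From now on we choose $o$ so that $\gamma_0\in H'$. We take for $L$ the
element of $\fr h$ such that $\exp\ad L$ is the hyperbolic component of
$\Ad\gamma_0$.

Let $\fr j\subset\fr u$ be the ideal of $\fr g$ generated by
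$\fr u\cap\fr h$ and by the eigenvectors of $L$ in $\fr u$ with non-zero
eigenvalue. Since $\fr g_0\subset\fr h'$, we have $\fr u=\fr j+\R^k$.

\begin{lem}\label{dist}
We have $\fr j\cap\R^k\subset V_0$. Consequently $t$ vanishes on
$\fr j\cap\fr h'$.
\end{lem}
\begin{proof}
Lift a Riemannian metric from $M$ to $\wt M$. For an adapted frame $u$
put $\nu(u)=\max(\|u\|,\|u^{-1}\|)$. Fix a frame $u_0$ at $o$ and write
$\nu(g)=\nu(gu_0)$. We claim that every compact $\mathcal K\subset G$
admits a constant $C$ such that
\begin{equation}\label{nu}
\nu(g\kappa)\le C\nu(g)^C\qquad(g\in G,\ \kappa\in\mathcal K).
\end{equation}
As $G$ is connected, we may assume that $\kappa$ is close to $1$. By the
inverse function theorem, $\kappa u_0$ is obtained from $u_0$ in four
steps. The first three are the time-one maps of horizontal fields
$(\zeta,0)$ with $|\zeta|\le1$ and with $\zeta$ in $T^+$, $T^-$ and
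$\R^k$, respectively. The fourth is the action of a bounded element of
the structure group. The same steps lead from $gu_0$ to $g\kappa u_0$.

The last two steps multiply $\nu$ by a bounded factor. In each of the
first two, a frame $u$ is transported along a geodesic whose initial
vector lies in $E^\pm$ and has length at most $\nu(u)$. This vector is
shortened to length at most $1$ by $\alpha(\mp sa)$, with
$s\le C+C\log\nu(u)$. Parallel transport along the shortened geodesic is
uniformly bounded, and $\|d\alpha(\pm sa)\|\le Ce^{Cs}$. This proves
\eqref{nu}.

Call a family $g_s\in G$, $s\in\R$, \emph{tame} if $g_s$ is a product of
a bounded number of factors of two kinds: elements of a fixed compact
set, and elements of $H$ whose norms on $T$, together with those of their
inverses, are bounded by a polynomial in $|s|$. By \eqref{nu}, the
quantity $\nu(gg_s)$ is then polynomially bounded, uniformly for $g$ in a
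compact set.

Let $q$ be a polynomial. If $y\in\fr u\cap\fr h$, then $\exp(q(s)y)$ is
tame, being unipotent and contained in $H$. If $[L,y]=cy$ with $c\ne0$,
it is tame because
$$\exp(\pm e^{c\tau}y)=\exp(\tau L)\exp(\pm y)\exp(-\tau L).$$
The same holds for the conjugates of these vectors $y$, and such
conjugates contain a basis $y_i$ of $\fr j$. For $v\in\fr j$, the
Campbell-Hausdorff formula and induction along the central series express
$\exp(sv)$ as a finite product of terms $\exp(q_l(s)y_{i_l})$ with
polynomials $q_l$. Thus $\exp(sv)$ is tame.

If also $v\in\R^k$, the derivative of $\alpha(sv)$ at $go$ has norm at
most $\nu(g)\nu(g\,\alpha(sv))$. Letting $g$ range over a compact set
which covers $M$, we obtain $v\in V_0$. Finally,
$\fr j\cap\fr h'=(\fr u\cap\fr h)\oplus(\fr j\cap\R^k)$.
\end{proof}

\section{The Weyl group}

The semisimple component of $\Ad\gamma_0$ is loxodromic in a Levi
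subgroup. It therefore centralizes a maximal split toral subalgebra
$\fr a$ of $\ad\fr g$ which contains $\ad L$. We also regard $\fr a$ as a
subalgebra of $\fr r$. Its roots in $\fr r$ are ordered by $L$, and $W$
denotes the Weyl group.

Let $Z_A\subset G$ be the connected subgroup whose Lie algebra is the
centralizer $\fr z(\fr a)$. Then $Z_A\subset H'$, because
$\fr z(\fr a)\subset\fr g_0$. Since $\gamma_0$ is regular, the
centralizer in $\fr g$ of its semisimple component is a Cartan
subalgebra, and this subalgebra lies in $\fr z(\fr a)$. The corresponding
centralizer in $H'$ has finitely many components, and it contains
$\Gamma_o$ by Lemma~\ref{reg}. Hence
$$\Gamma_A=\Gamma_o\cap Z_A$$
has finite index in $\Gamma_o$. If $w\in G$ normalizes $\fr a$, then
$w\Gamma_Aw^{-1}\subset H'$. In other words, $\Gamma_A$ fixes all the
Weyl translates of the orbit of $o$.

The images $\fr q^\pm$ of $\fr p^\pm$ in $\fr r$ contain opposite minimal
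parabolic subalgebras. By the grading, the image of $\fr h'$ is
$\fr l=\fr q^+\cap\fr q^-$.

\begin{lem}\label{opp}
The parabolic subalgebras $\fr q^+$ and $\fr q^-$ are opposite.
\end{lem}
\begin{proof}
An element of the Weyl group of $\fr q^+$ is represented by some
$w\in P^+$ normalizing $\fr a$. The orbit of $wo$ lies in the weak
unstable leaf of $o$ and is fixed by a power of $\gamma_0$. Since
$t(\gamma_0)\in\mathcal C$, there is only one such orbit. So $w\in H'$,
and $w$ normalizes $\fr q^-$. By symmetry, $\fr q^+$ and $\fr q^-$ have
the same Weyl group, hence the same Levi factor.
\end{proof}

Thus $\fr l$ is reductive. Choose a Levi subalgebra of $\ad\fr h$
containing $\fr a$, and then a Levi subalgebra of $\ad\fr g$ containing
the first one. The preimage of the second in $\fr g$ is
$\fr r_1\oplus\fr z$, where $\fr r_1\cong[\fr r,\fr r]$ is semisimple,
$\fr z$ is the radical, and $[\fr r_1,\fr z]=0$. We represent $W$ in the
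connected subgroup with Lie algebra $\fr r_1$.

For $y\in\fr a\cap[\fr r,\fr r]$, let $\theta(y)\in V$ be the value of
$t$ on the lift of $y$ to $\fr r_1$. The map $\theta$ vanishes on the
coroots of $\fr l$, because their lifts lie in $[\fr h',\fr h']$. Let
$\lambda:Z_A\to\fr a$ be the homomorphism given by the logarithm of the
hyperbolic component.

\begin{lem}\label{weyl}
For $h\in Z_A$ and $w\in W$,
$$t(whw^{-1})=t(h)+\theta\bigl(w\lambda(h)-\lambda(h)\bigr).$$
\end{lem}
\begin{proof}
The homomorphism $h\mapsto t(whw^{-1})-t(h)$ is trivial on the centre of
$G$, so it factors through $\Ad Z_A$. The Lie algebra of $Z_A$ is the sum
of $\fr z$, of $\fr j\cap\fr z(\fr a)$, and of the compact and split
parts of $\fr r_1\cap\fr z(\fr a)$. The differential of our homomorphism
vanishes on the first summand, which is centralized by $w$. It vanishes
on the second by Lemma~\ref{dist}, and on the third because this summand
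generates a compact subgroup of $\Ad Z_A$. On the fourth it equals
$y\mapsto\theta(wy-y)$.
\end{proof}

The following is the main step in higher rank.

\begin{pro}\label{minimal}
There is a decomposition into ideals $\fr r=\fr s\oplus\fr r'$, with
$\fr s$ semisimple without compact factors, such that
$\fr r'\subset\fr l$ and $\fr q^\pm\cap\fr s$ are minimal parabolic
subalgebras of $\fr s$.
\end{pro}
\begin{proof}
The set $t(\Gamma_A)$ spans $V$, and $|\lambda|\le C|t|$ on $\Gamma_A$ by
\eqref{spec}. So $\lambda|_{\Gamma_A}$ is the composition of $t$ with a
linear map $V\to\fr a$, which we again call $\lambda$. Put
$$t_w(x)=x+\theta\bigl(w\lambda(x)-\lambda(x)\bigr),\qquad x\in V.$$
By Lemma~\ref{weyl}, $t(w\gamma w^{-1})=t_w(t(\gamma))$ for
$\gamma\in\Gamma_A$. Applying \eqref{spec} to these conjugates, we get
$|\lambda(x)|\le C|t_w(x)|$. If $t_w(x)=0$, then $\lambda(x)=0$ and so
$x=0$. Thus $t_w$ is invertible. Let $x_w=t_w^{-1}(a)$.

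Choose $\gamma_n\in\Gamma_A$ with $t(\gamma_n)=nx_w+O(1)$. Then
$t(w\gamma_nw^{-1})=na+O(1)$. By the Anosov property, the eigenvalues of
$w\gamma_nw^{-1}$ on $T^+$ grow exponentially with $n$. Since
$\fr r/\fr q^-$ is a quotient of $T^+$, we conclude that
\begin{equation}\label{pos}
\text{every positive root outside $\fr l$ is positive on }
w\lambda(x_w).
\end{equation}

Fix a simple root $\beta$ outside $\fr l$. Let $\varpi$ be the linear
form on $\fr a$ which equals $1$ on the coroot $\beta^\vee$ and vanishes
on the other simple coroots and on the centre. Let $W_\beta$ be generated
by the Weyl group $W_{\fr l}$ of $\fr l$ and the reflection $s_\beta$. If
$w,w'\in W_\beta$ and $w'\notin W_{\fr l}w$, then
\begin{equation}\label{max}
\varpi\bigl(w'\lambda(x_w)\bigr)<\varpi\bigl(w\lambda(x_w)\bigr).
\end{equation}
Indeed, by \eqref{pos} an element of $W_{\fr l}$ carries $w\lambda(x_w)$
to a dominant vector on which $\beta>0$. On the other hand, for
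$u\in W_\beta\setminus W_{\fr l}$, the form $\varpi-u\varpi$ is a
non-negative combination of simple roots in which $\beta$ occurs.

Put $b=\theta(\beta^\vee)$. Since $\theta$ kills the coroots of $\fr l$,
$$t_w(x)=x+\bigl(\varpi(w\lambda(x))-\varpi(\lambda(x))\bigr)\,b,
\qquad w\in W_\beta.$$
If $b=0$, then $x_1=x_{s_\beta}$, and the two corresponding inequalities
\eqref{max} contradict each other. So $b\ne0$. Every $t_w$ with
$w\in W_\beta$ then maps the line $a+\R b$ bijectively onto itself. On
this line we can write $t_w=a+f_wb$, where $f_w$ is a non-constant affine
function vanishing at $x_w$. Now \eqref{max} says that
$$f_{w'}(x_w)<0\qquad\text{whenever }W_{\fr l}w'\ne W_{\fr l}w.$$
Two affine functions whose slopes have the same sign cannot each be
negative at the zero of the other. Hence $W_{\fr l}$ has at most two
cosets in $W_\beta$.

If a simple root $\beta'$ of $\fr l$ were adjacent to $\beta$, then
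$\varpi$, $s_\beta\varpi$ and $s_{\beta'}s_\beta\varpi$ would be
distinct, giving three cosets. So the simple roots outside $\fr l$ form a
union of components of the Dynkin diagram. Let $\fr s$ be the sum of the
corresponding simple ideals, and $\fr r'$ the complementary ideal.
\end{proof}

\section{Lattices}

Let $S$ be the adjoint group of $\fr s$, and let $\Lambda$ be the image
of $\Gamma$ in $S$. We denote by $\wt G$ and $\wt S$ the universal
covering groups. Let $\wt\Gamma$ and $\wt H'$ be the preimages of
$\Gamma$ and $H'$ in $\wt G$, and lift $\gamma_0$ to $\wt\Gamma$. The
connected subgroups of $\wt G$ with Lie algebras $\fr u$ and $\fr j$ are
denoted by $U$ and $J$. They are simply connected and nilpotent.

Lift $\fr s$ to $\fr r_1$, and lift $\fr r'$ to the chosen Levi
subalgebra of $\fr h$. The two lifts commute, since their bracket lies in
$\R^k$ and $\fr s$ has no characters. Thus $\fr k=\fr j+\fr r'+V_0$ is an
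ideal of $\fr g$. By Lemma~\ref{dist}, $\fr g/\fr k=\fr s\oplus V$. We
obtain a surjective homomorphism with connected kernel
$$\rho:\wt G\longrightarrow\wt S\times V.$$

\begin{lem}\label{bound}
There is a neighbourhood $\mathcal O$ of $\rho(\gamma_0)$ such that the
regular elements $\gamma\in\wt\Gamma$ with $\rho(\gamma)\in\mathcal O$
have uniformly bounded adjoint spectral radius.
\end{lem}
\begin{proof}
The map $\Ad\gamma_0-1$ is invertible on $\fr g/\fr h'$. Therefore
$(g,h)\mapsto\rho(ghg^{-1})$ is a submersion
$\wt G\times\wt H'\to\wt S\times V$ at $(1,\gamma_0)$. If $\mathcal O$ is
small, $\gamma$ is thus conjugate to $\kappa h_0$, where
$\kappa\in\ker\rho$ and $h_0\in\wt H'$ is close to $\gamma_0$. The
algebra $\fr r'+V_0$ lies in $\fr h'$ and is killed by $t$. So we may
write $\kappa h_0=uh$, with $u\in J$, $h\in\wt H'$ and $t(h)=t(h_0)$.

The element $h$ is regular, because $r(h)=r(uh)$. Let $J_0$ be the
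connected subgroup with Lie algebra $\fr j\cap\fr h'$, and consider the
map $xJ_0\mapsto uhxh^{-1}J_0$ of $J/J_0$. The lower central series $J^i$
presents $J/J_0$ as a tower of affine bundles
$J/J_0J^{i+1}\to J/J_0J^i$. On the fibre over a fixed point our map is
affine, and its linear part is induced by $\Ad h$ on a subquotient of
$T$. By Lemma~\ref{reg}, this linear part does not have the eigenvalue
$1$. By induction there is a fixed point $xJ_0$, which means that
$x^{-1}uhx\in J_0h$.

Lemma~\ref{dist} gives $t(J_0)=0$. Hence $\gamma$ fixes an orbit with
translation $t(h_0)$. This is bounded, and \eqref{spec} applies.
\end{proof}

\begin{pro}\label{discrete}
The group $\Lambda$ is discrete. If $\wt\Gamma_1$ is the kernel of
$\wt\Gamma\to S$, then $[\wt\Gamma,\wt\Gamma_1]\subset U$.
\end{pro}
\begin{proof}
Consider the closure of the image of $\wt\Gamma$ modulo the radical of
$\wt G$. Its Lie algebra is solvable by (A), and it is an ideal by
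Zariski density. So this image is discrete. Its normalizer is discrete
and contains the centre. Hence the image of $\Gamma$ in the adjoint group
of $[\fr r,\fr r]$ is discrete.

Put $\Gamma'=[\wt\Gamma,\wt\Gamma]$, so that $\rho(\Gamma')\subset\wt S$.
Let $\mathcal O_n$ be a basis of symmetric neighbourhoods of $1$ in
$\wt S$ with $\mathcal O_{n+1}^2\subset\mathcal O_n$, and let
$$\Delta_n=\{\delta\in\Gamma':\rho(\delta)\in\mathcal O_n\}.$$
The Zariski closures of the sets $r(\Delta_n)$ decrease, so they are all
equal to one set $D$ for large $n$. Fix such an $n$ with
$\rho(\gamma_0)\mathcal O_n\subset\mathcal O$. The set $D$ is a group,
since $\Delta_{n+1}^2\subset\Delta_n$. It is normalized by
$r(\wt\Gamma)$, hence normal in $R$. It lies in the derived group of $R$,
and it is Zariski connected by neatness.

Suppose that $D$ is non-trivial. Its Lie algebra $\fr d$ is then a
non-zero semisimple ideal of $\fr r$. The image of $\Delta_{n+1}$ in
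$\operatorname{Aut}\fr d$ is infinite and lies in a discrete subgroup, so
it is unbounded. Choose $\delta_i\in\Delta_{n+1}$ such that, as operators
on $\fr d$,
$$\|\delta_i\|\to\infty,\qquad \delta_i/\|\delta_i\|\to e\ne0.$$
The linear span of $D$ in $\operatorname{End}\fr d$ is a semisimple
algebra which contains $e$ and $\gamma_0^{\pm1}$. Its trace form is
non-degenerate. Hence $d\mapsto\tr_{\fr d}(\gamma_0de)$ is a non-zero
polynomial on $D$.

The polynomials $d\mapsto p(r(\gamma_0)\,d\,r(\delta_i))$ on $D$ are also
non-zero, as one sees at $d=r(\delta_i)^{-1}$. They lie in a fixed
finite-dimensional space. After normalization and passage to a
subsequence, they converge to some $p_\infty\ne0$. As $D$ is irreducible,
there is $\delta\in\Delta_{n+1}$ at which neither $p_\infty$ nor the
trace polynomial vanishes. For large $i$, the elements
$\gamma_0\delta\delta_i$ are then regular, and their traces on $\fr d$
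are unbounded. This contradicts Lemma~\ref{bound}.

Therefore $r(\Delta_n)=\{1\}$. Taking $\mathcal O_n$ small, we see that
$\rho(\Gamma')$ is discrete in $\wt S$. It is also Zariski dense. Its
normalizer is thus discrete, and it contains both the centre of $\wt S$
and the image of $\wt\Gamma$. So $\Lambda$ is discrete.

Finally, let $\gamma\in\wt\Gamma$ and $\delta\in\wt\Gamma_1$. The image
of $\delta$ in $\wt S$ is central, so $[\gamma,\delta]\in\Delta_n$ and
$r([\gamma,\delta])=1$. By Zariski density, $r(\delta)$ is central in
$R$. Then $\delta$ is central in the connected group $\wt G/U$, which
proves the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{struct}}
Homogeneity is Proposition~\ref{hom}. By Proposition~\ref{discrete}, the
group $\Lambda$ is discrete and the kernel of $\Gamma\to\Lambda$ is
solvable.

Let $A\subset S$ be the connected split torus determined by $\fr a$, and
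let $M_0A$ be its centralizer, with $M_0$ compact. By
Proposition~\ref{minimal}, $H'$ maps into $M_0A$. This gives a
$G$-equivariant fibration of the orbit space $G/H'$ over $S/M_0A$, which
is the orbit space of the Weyl chamber flow on $S/M_0$. It remains to
prove that $\Lambda$ is cocompact.

The principal $A$-bundle $S/M_0\to S/M_0A$ pulls back to $\wt M$ and
descends to $M$. There it has a smooth section, since $A$ is
contractible. We obtain a $\Gamma$-equivariant map $f:\wt M\to S/M_0$
over $S/M_0A$. Write
$$f(\alpha(sa)z)=f(z)\exp y(s,z).$$
Each positive root space $\fr s_\beta$ defines an invariant subquotient
of $E^+$. The map $f$ endows it with a norm which descends to $M$, and
$\alpha(sa)$ multiplies this norm by $e^{-\beta(y(s,z))}$. The Anosov
property therefore gives
\begin{equation}\label{deep}
\beta(y(s,z))\to-\infty\quad\text{as }s\to+\infty,
\end{equation}
uniformly in $z$, for every positive root $\beta$ of $\fr s$.

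Let $x_0$ be a point of the symmetric space of $S$ lying on the flat of
$A$. Suppose that $\Lambda$ is not cocompact. The Dirichlet domain
centred at $x_0$ then contains a geodesic ray from $x_0$. The Busemann
function $\mathsf b$ of this ray is non-negative on $\Lambda x_0$. Since
$M$ is compact, $\mathsf b$ is bounded below on $f(\wt M)x_0$.

On the other hand, $G$ maps onto $S$. So we can choose $z$ such that the
endpoint of the ray lies in the closure of the chamber at infinity
defined by $f(z)$ and the negative Weyl chamber. On the flat $f(z)Ax_0$
we then have
$$\mathsf b(f(z)\exp(y)x_0)=\mathrm{const}-\langle\eta,y\rangle,$$
with $\eta\ne0$ in the closed negative chamber. The form
$\langle\eta,\cdot\rangle$ is a non-positive combination of simple roots.
By \eqref{deep}, $\mathsf b$ tends to $-\infty$ along
$f(\alpha(sa)z)x_0$, a contradiction.\hfill$\Box$

\subsection{Proof of Theorem~\ref{main}}
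After passing to a finite cover, $\Lambda$ is a product of irreducible
cocompact lattices in factors of $S$ \cite[Theorem 5.22]{Ra}. These
lattices are torsion-free by neatness.

Suppose first that one of them, $\Lambda_1\subset S_1$, has real rank
one. The $S_1$-component $f_1$ of $f$ takes values in the unit tangent
bundle of the symmetric space of $S_1$. It covers a submersion of the
orbit space onto the space of geodesics. Let $y_1$ be the corresponding
component of $y$, and replace $f_1(z)$ by
$$f_1(z)\exp\Bigl(\frac1\tau\int_0^\tau y_1(s,z)\,ds\Bigr).$$
The new map is equivariant. Along $\alpha(sa)$ it moves with velocity
$y_1(\tau,z)/\tau$, which is bounded away from zero for a large fixed
$\tau$, by \eqref{deep}. It is therefore a submersion which maps each
orbit onto a geodesic. Dividing by $\Gamma$ and $\Lambda_1$, we obtain
b).

Suppose now that no factor has real rank one. This includes the case of
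trivial $S$. Let $N$ be the Malcev closure of $\wt\Gamma\cap U$. It is
normalized by $\wt\Gamma$, hence normal in $\wt G$ by Zariski density.
The group $G_2=\wt G/N$ is simply connected, and the image $\Gamma_2$ of
$\wt\Gamma$ in it is discrete.

By Proposition~\ref{discrete}, the image of $\wt\Gamma_1$ is central in
$\Gamma_2$. By Zariski density, it acts trivially on $\ad\fr g_2$. So the
action of $\wt\Gamma$ on $\ad\fr g_2$ is a representation of $\Lambda$.
The Lie algebra of its Zariski closure is $\fr g_2$ modulo its second
centre, and this algebra has $\fr s$ as a quotient. By (M), it is the sum
of $\fr s$ and a compact semisimple algebra. Hence the radical of
$\fr g_2$ is its second centre. It is nilpotent of step at most two and
commutes with a Levi factor. We conclude that
$$G_2=\wt S\times K_2\times N_2,$$
with $K_2$ compact and $N_2$ nilpotent of step at most two.

The group $\Gamma_2\cap(\wt S\times K_2)$ contains the second derived
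group of $\Gamma_2$. By (M), its image $\Lambda'$ in $S$ has finite index
in $\Lambda$. We claim that it is cocompact in $\wt S\times K_2$.
Otherwise its projection to $\wt S$ meets the centre $\pi_1(S)$ in a
subgroup of infinite index. This subgroup is killed by a non-zero
homomorphism $\chi:\pi_1(S)\to\R$. The central extension defined by
$\chi$ then splits over $\Lambda'$. But its class in $H^2(\Lambda';\R)$
is represented by a non-zero invariant 2-form on a compact locally
symmetric space. Such a form is parallel, hence not exact. This proves
the claim.

It follows that $\Gamma_2$ projects to a discrete subgroup of $N_2$. If
$N_1$ is its Malcev closure, then $\Gamma_2$ is cocompact in
$\wt S\times K_2\times N_1$. The preimage of the latter group in $\wt G$
is connected and contains $\wt\Gamma$ cocompactly. Its image
$G_1\subset G$ is a closed connected subgroup in which $\Gamma$ is a
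cocompact lattice. In particular, $G_1$ acts properly on $\wt M$.

By Zariski density $G_1$ is normal in $G$, and $G/G_1$ is nilpotent.
Therefore $G_1\backslash\wt M$ is a homogeneous space of a nilpotent
group. It is simply connected because $G_1$ is connected, so it is
diffeomorphic to a Euclidean space. It is also compact, because
$\Gamma\subset G_1$. Hence it is a point. Thus $G_1$ acts properly and
transitively on $\wt M$ and commutes with $\alpha$, which proves
a).\hfill$\Box$

\subsection{Proof of the corollaries}
An invariant metric provides an invariant connection and an invariant
smooth measure, so the compact orbits are dense. If $F$ is an invariant
2-form which is non-degenerate on $E^+\oplus E^-$, then $E^\pm$ are
isotropic for $F$. Hence $F(\cdot,P\cdot)$ is a transverse paraHermitian
metric. We extend it to $TM$ by declaring the $X_i$ to be orthonormal and
orthogonal to $E^\pm$. A contact action preserves such a form $F$, namely
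the differential of one of its defining 1-forms. This proves
Corollary~\ref{para}.

In case b), a subgroup of finite index of $\pi_1(M)$ maps onto a
cocompact lattice of real rank one. This is impossible for an amenable
group. For an irreducible lattice of higher rank it is excluded by
superrigidity.\hfill$\Box$

\section{Examples}

Weyl chamber flows and suspensions of hyperbolic $\mathbb Z^k$-actions by
nilmanifold automorphisms have analytic splittings and preserve a
connection and a volume. They illustrate case a). The next example, built
from the time changes of Ghys \cite{Gh}, shows that case b) is needed.

\begin{example}\label{ex}
Let $X$ generate the geodesic flow of a closed hyperbolic surface, and
let $\vartheta$ be its contact form. Let $\eta$ be the pull-back of a
small closed non-exact 1-form on the surface. The Reeb field of
$\vartheta+\eta$ is $X/(1+\eta(X))$. It is Anosov and has the same weak
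bundles as $X$. Its strong bundles are the intersections of these with
$\ker(\vartheta+\eta)$, so they are smooth.

On a closed geodesic $c$ of length $\ell$, the positive Lyapunov exponent
of this flow is $\ell/(\ell+\int_c\eta)$. If $\int_c\eta\ne0$, the two
orientations of $c$ give different values. The product of this flow with
$k-1$ geodesic flows of closed hyperbolic surfaces satisfies the
hypotheses of Corollary~\ref{para}. No finite cover of it is algebraic,
since an algebraic action has the same Lyapunov exponents at all points.
\end{example}

We do not know whether the smoothness of $E^\pm$ can be dropped from
Theorem~\ref{main} when case b) is enlarged to allow arbitrary Anosov
flows as factors of the orbit foliation.

\end{document}
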